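\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\qfor}{\quad\text{for }}
\newenvironment{subproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\begin{document}
\title[On a conjecture of Blumenthal]{On a conjecture of Blumenthal: the maximum modulus determines a transcendental entire function}
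\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blumenthal's conjecture, which appears in Hayman's 1967 collection of problems, asserts that an entire function $f$ is determined, up to rotations and reflections, by its maximum modulus $M(r,f)$. It is known to hold for polynomials with at most four terms.

We prove the conjecture for every transcendental entire function, and for every polynomial with simple zeros. We also show that if $f$ has infinite order, or has infinitely many zeros, or satisfies $f(0)f'(0)\neq0$, then $f$ is already determined by the values of $M(r,f)$ on any sequence of radii tending to zero.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{maximum modulus} of an entire function $f$ is
\[
M(r,f):=\max_{|z|=r}|f(z)|,\qfor r\geq0.
\]
It does not change if we rotate the domain or the range of $f$, or if we replace $f$ by its reflection $f^*(z):=\overline{f(\bar z)}$. This paper asks whether any other information is lost in passing from $f$ to $M(r,f)$.

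\begin{definition}
Two entire functions $f$ and $g$ are \emph{equivalent} if there are constants $\alpha,\beta$ of modulus one such that $g(z)\equiv\alpha f(\beta z)$ or $g(z)\equiv\alpha f^*(\beta z)$.
\end{definition}

The fine structure of $M(r,f)$ was first investigated by Blumenthal \cite{Blu}, who showed in 1907 that it is piecewise analytic. Hayman \cite{Hay51} described its behaviour near $r=0$. Away from the origin, the points at which the maximum is attained can behave wildly. Hardy \cite{Hardy} showed that they can jump infinitely often, and Pardo-Sim\'on and Sixsmith \cite{PS} showed that jumps can be placed at any sequence of radii increasing to infinity.

\emph{Blumenthal's conjecture} states that two entire functions with the same maximum modulus are equivalent. It is Problem 2.15 in Hayman's collection; see \cite{HL}. Hayman, Tyler and White \cite{HTW} proved it when both functions are polynomials with at most four non-zero terms. This is the result recorded in \cite[Update 2.15]{HL}, and we know of no later progress.

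Our main result settles the conjecture for all transcendental functions.

\begin{theorem}\label{th:main}
Let $f$ be a transcendental entire function, and let $g$ be an entire function such that $M(r,f)=M(r,g)$ for all $r>0$. Then $f$ and $g$ are equivalent.
\end{theorem}

For most functions, including most polynomials, far less information is needed.

\begin{theorem}\label{th:local}
Let $f$ and $g$ be entire functions such that
\begin{equation}\label{eq:hyp}
M(r_n,f)=M(r_n,g),\qfor n\in\N,
\end{equation}
where $(r_n)$ is a sequence of positive numbers tending to zero. Then $f$ and $g$ are equivalent, provided that at least one of the following holds.
\begin{enumerate}[\upshape(a)]
\item The function $f$ has infinite order, or has infinitely many zeros.
\item We have $f(0)\neq0$ and $f'(0)\neq0$.
\item The function $f$ is a polynomial with no multiple zero in $\C\setminus\{0\}$.
\end{enumerate}
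\end{theorem}

Some condition on $f$ is necessary here. If $|z|=r$ and $x=\Rea z$, then
\[
|(1-z)e^z|^2=(1+r^2-2x)e^{2x}\leq e^{r^2},
\]
with equality when $x=r^2/2$. So $(1-z)e^z$ and $e^{z^2/2}$ have the same maximum modulus for $r\leq2$. (This example is not new; to our knowledge it goes back to Hayman.) Similarly, by the inequality of the arithmetic and geometric means, $(1-z)^3(1+3z)$ and $(1+3z^2)^2$ have the same maximum modulus for $r\leq1$.

The proofs start from the classical fact that $A(z)=zf'(z)/f(z)$ is real wherever the maximum modulus is attained. Li \cite{Li} has recently answered a question of Erd\H{o}s, on the number of such points, by continuing the product $zw$ along the curve $A(z)=A^*(w)$ and examining where this product is small. We use the same curve and the same product, but we must compare two functions, and recover the factors from the product. The study of equations $A(z)=B(w)$ through monodromy and expansions at infinity goes back, for polynomials, to Ritt \cite{Ritt} and Fried \cite{Fried}.

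\begin{remark}
We do not prove the conjecture for all polynomials. The case that remains open concerns polynomials with multiple zeros that are also degenerate in several other ways; see Corollary~\ref{cor:poly}.
\end{remark}

\subsection*{Structure}
In Section~\ref{S.simple} we turn the hypothesis into a functional equation, and solve it in a simple case that shows the main idea. Section~\ref{S.background} collects the results that we quote, and sets up a monodromy group for transcendental functions. Theorem~\ref{th:main} is proved in Section~\ref{S.main}, and Theorem~\ref{th:local} in Section~\ref{S.local}.

\subsection*{Notation}
We write $D(a,r)$ for the open disc with centre $a$ and radius $r$, and $\ii$ for the imaginary unit. The notation $h^*$ is used for meromorphic functions and for germs at the origin, as well as for entire functions. The number of poles, with multiplicity, of a meromorphic function $h$ on a compact Riemann surface is $\deg h$. Two subgroups of a group are \emph{commensurable} if their intersection has finite index in both.

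\section{A functional equation, and a simple case}\label{S.simple}
From now on, $f$ and $g$ are entire functions satisfying \eqref{eq:hyp}. If
\[
f(z)=cz^m\bigl(1+az^k+O(z^{k+1})\bigr),\qquad ac\neq0,\ k\geq1,
\]
then $M(r,f)=|c|r^m(1+|a|r^k+O(r^{k+1}))$ as $r\to0$. So if one of $f,g$ is zero or a monomial, then so is the other, and they are equivalent. Otherwise they have the same values of $m$, $|c|$, $k$ and $|a|$. We may divide both functions by $|c|z^m$, apply a common dilation to the variable, and replace either by an equivalent function. We can therefore assume that both have the form
\begin{equation}\label{eq:normal}
1+z^k/k+O(z^{k+1}).
\end{equation}

Set $(f_1,f_2,f_3,f_4):=(f,f^*,g,g^*)$, and
\[
A_i(z):=\frac{zf_i'(z)}{f_i(z)}=z^k+O(z^{k+1}),\qfor 1\leq i\leq4.
\]
The following facts are elementary.

\begin{observation}\label{obs:A}
The poles of $A_i$ in $\C$ are the zeros of $f_i$. They are simple, and the residue of $A_i(z)/z$ at each is a positive integer. The function $A_i$ is rational if and only if $f_i=Pe^Q$ for polynomials $P$ and $Q$. In that case $A_i(\infty)=\deg P\geq1$ if $Q$ is constant, and $A_i(\infty)=\infty$ otherwise.
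\end{observation}

Let $\phi_i$ be the unique holomorphic germ at the origin such that
\[
A_i(\phi_i(\tau))=\tau^k\quad\text{and}\quad\phi_i(\tau)=\tau+O(\tau^2).
\]
Then $\phi_2=\phi_1^*$ and $\phi_4=\phi_3^*$, and $\phi_i$ determines $f_i$. The next lemma rests on the local description of the maximum modulus in \cite{Hay51}; see also \cite{EPS}.

\begin{lemma}\label{lem:equation}
After replacing $f(z)$ and $g(z)$ by $f(\omega z)$ and $g(\omega'z)$, for suitable $k$th roots of unity $\omega$ and $\omega'$, we have
\begin{equation}\label{eq:main}
\phi_1\phi_2=\phi_3\phi_4.
\end{equation}
\end{lemma}
\begin{proof}
Let $r$ be small, and suppose that $|z|=r$ and $|f(z)|=M(r,f)$. Then $A_1(z)$ is real, because the angular derivative of $\log|f|$ is $-\operatorname{Im}A_1$. Moreover $|A_1(z)|\sim r^k$ and $0<\log|f(z)|=A_1(z)/k+O(r^{k+1})$, so $A_1(z)>0$. Hence $z=\phi_1(\omega\tau)$ with $\omega^k=1$ and $\tau>0$.

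For each such $\omega$, the equation $|\phi_1(\omega\tau)|=r$ has a unique small positive solution $\tau=\tau_\omega(r)$, and this is real analytic in $r$ at $0$. So is
\[
u_\omega(r):=\log\bigl|f\bigl(\phi_1(\omega\tau_\omega(r))\bigr)\bigr|.
\]
We have $\log M(r,f)=\max_\omega u_\omega(r)$, and by analyticity a single $\omega$ gives the maximum for all small $r>0$. After a rotation, $\omega=1$. Taking real parts in $d\log f=A_1\,d\log z$, we obtain $ru_1'(r)=\tau_1(r)^k$.

Treat $g$ in the same way. By \eqref{eq:hyp} and the identity theorem, $f$ and $g$ give the same function $u_1$, and hence the same function $\tau_1$. Thus $|\phi_1(\tau)|^2=|\phi_3(\tau)|^2$ for small $\tau>0$, which gives \eqref{eq:main}.
\end{proof}

We assume \eqref{eq:main} for the rest of the paper. Note that we are free to exchange the indices $1$ and $2$, or $3$ and $4$, or the pairs $(1,2)$ and $(3,4)$.

\begin{observation}\label{obs:mobius}
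Suppose that $\phi_j$ is a M\"obius function of $\phi_i$, for some $i\in\{1,2\}$ and $j\in\{3,4\}$. Then $f$ and $g$ are equivalent. In particular, this is so if $\phi_j/\phi_i$ is constant.
\end{observation}
\begin{proof}
We can assume that $(i,j)=(1,3)$. Then $\phi_3=\phi_1/(1+c\phi_1)$ for some $c\in\C$, and so $\phi_4=\phi_2/(1+\bar c\phi_2)$. If $c=0$, then $g=f$. Otherwise \eqref{eq:main} gives $(1+c\phi_1)(1+\bar c\phi_2)=1$, that is, $c\phi_3=-\bar c\phi_2$. Comparing derivatives at the origin, we find that $\phi_3=\phi_2$, and so $g=f^*$.
\end{proof}

To see how \eqref{eq:main} will be used, suppose for a moment that $f$ and $g$ are polynomials and that $k=1$. Then $\phi_i$ is a branch of the algebraic function $A_i^{-1}$ with a simple zero at the origin, and every other branch has a finite non-zero limit there. Continue \eqref{eq:main} around a loop based near the origin, and compare the orders of vanishing of the two sides. We see that $\phi_1$ or $\phi_2$ returns to itself if and only if $\phi_3$ or $\phi_4$ does. In other words, the stabilisers $H_i$ of these branches satisfy $H_1\cup H_2=H_3\cup H_4$. No group is the union of two proper subgroups, so a maximal one of these four groups equals one on the other side. The two corresponding branches are then rational functions of each other, and Observation~\ref{obs:mobius} applies.

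There are two difficulties in general. The functions $A_i^{-1}$ may have infinitely many branches and a dense set of singularities. Also, when $k>1$, several branches vanish at the origin, and the stabilisers can then only be shown to be commensurable.

\section{Background to the proofs}\label{S.background}
We use four known theorems. The first is the star theorem of Gross \cite{Gross}; see also \cite[Chapter XI]{Nev}.

\begin{theorem}\label{th:gross}
Let $A$ be a non-constant meromorphic function in $\C$. Any branch of $A^{-1}$ that is holomorphic at $t\in\C$ can be continued holomorphically along the whole ray $\{t+se^{\ii\theta}:s\geq0\}$, for almost every $\theta$.
\end{theorem}

The second is a Phragm\'en--Lindel\"of theorem of Fuchs \cite[Theorem 1]{Fuchs}.

\begin{theorem}\label{th:fuchs}
Let $F$ be holomorphic in an unbounded domain $V\subsetneq\C$, and suppose that $\limsup_{z\to\xi}|F(z)|\leq1$ at every finite boundary point $\xi$. Then $|F|\leq1$ in $V$, or $V$ contains a punctured neighbourhood of infinity and $F$ has a pole at infinity, or
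\[
\frac{1}{\log r}\,\log\sup\{|F(z)|:z\in V,\ |z|=r\}\to\infty\quad\text{as }r\to\infty.
\]
\end{theorem}

The last two are due to Stoll \cite{Stoll} and to Neumann \cite{Neumann} respectively.

\begin{theorem}\label{th:stoll}
A closed analytic subset of $\C^2$ of pure dimension one is algebraic if its area in the ball of radius $R$ about the origin is $O(R^2)$ as $R\to\infty$.
\end{theorem}

\begin{theorem}\label{th:neumann}
If a group is the union of finitely many cosets of subgroups, then one of these subgroups has finite index.
\end{theorem}

We now construct a monodromy group. Let $E$ be the countable set of all critical values of $A_1,\dots,A_4$. For $t\in\C\setminus E$, we identify the points of $A_i^{-1}(t)\subset\C$ with the holomorphic branches of $A_i^{-1}$ at $t$.

\begin{definition}
A path in $\C$, with endpoints $t,t'\notin E$, is \emph{good} if, for each $i$, every holomorphic branch of $A_i^{-1}$ at either endpoint can be continued holomorphically along the path to the other endpoint. We call the resulting bijections $A_i^{-1}(t)\to A_i^{-1}(t')$ \emph{transport} along the path.
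\end{definition}

\begin{lemma}\label{lem:good}
There is a set $T\subset\C\setminus E$, whose complement has zero area, such that every path with endpoints in $T$ is a uniform limit of good paths with the same endpoints.
\end{lemma}
\begin{proof}
Consider the set of pairs $(t,t')$ for which some holomorphic branch of some $A_i^{-1}$ at $t$ cannot be continued along the segment $[t,t']$. Continuability is an open condition on the branch and on $t'$, so this set is $\sigma$-compact. There are only countably many branches at each $t$, so the set has measure zero, by Theorem~\ref{th:gross} and Fubini's theorem. Hence almost every segment is good. Let $T$ consist of those $t\notin E$ for which $[t,t']$ is good for almost every $t'$. Approximate the given path by a polygon with at least one interior vertex. For almost every choice of the interior vertices, all the edges are good.
\end{proof}

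We shall use this together with the fact that the result of an analytic continuation is unchanged by a small perturbation of the path that fixes its endpoints.

Choose $\epsilon\in(0,1)$ so that each $\phi_i$ is univalent near $\overline{D(0,\epsilon)}$, and satisfies $|\tau|/2\leq|\phi_i(\tau)|\leq2|\tau|$ there. Set $\Delta:=D(0,\epsilon^k)$ and $U_i:=\phi_i(D(0,\epsilon))$. Then $U_i$ is a component of $A_i^{-1}(\Delta)$, and
\begin{equation}\label{eq:size}
\begin{aligned}
\tfrac12|A_i(z)|^{1/k}\leq|z|&\leq2|A_i(z)|^{1/k},&&\text{for }z\in U_i,\\
|z|&\geq\epsilon/2,&&\text{for }z\notin U_i.
\end{aligned}
\end{equation}
Let $\chi_i$ be the indicator function of $U_i$. Fix $\tau_0\neq0$ with $t_0:=\tau_0^k\in T\cap\Delta$, and set
\[
\Omega_i:=A_i^{-1}(t_0)\quad\text{and}\quad x_i:=\phi_i(\tau_0)\in\Omega_i.
\]
Note that $\Omega_i\cap U_i$ has exactly $k$ points. Transport along good loops based at $t_0$ defines a group $G$ of permutations of the disjoint union of the sets $\Omega_i$. Let $H_i\subset G$ be the stabiliser of $x_i$. Finally, let $X_{ij}$ be the irreducible component of the analytic curve
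\[
\{(z,w)\in\C^2:A_i(z)=A_j(w)\}
\]
that contains the image of the germ $(\phi_i,\phi_j)$.

\begin{lemma}\label{lem:algebraic}
For all $i$ and $j$, the following hold.
\begin{enumerate}[\upshape(1)]
\item The set $X_{ij}\cap(\Omega_i\times\Omega_j)$ is the $G$-orbit of $(x_i,x_j)$. In particular, $G$ is transitive on $\Omega_i$.
\item The groups $H_i$ and $H_j$ are commensurable if and only if $\phi_i$ and $\phi_j$ are algebraically dependent over $\C$.
\item If $H_i=H_j$, then $\phi_j$ is a M\"obius function of $\phi_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Remove from $X_{ij}$ the discrete set where $z$ is a pole or critical point of $A_i$, or $w$ is a pole or critical point of $A_j$. What remains is a connected Riemann surface on which $t=A_i(z)$ is everywhere a local coordinate. By Lemma~\ref{lem:good}, any two of its points with $t\in T$ are related by transport along a good path. Conversely, transport preserves $X_{ij}$, by the identity theorem. This proves (1); the last statement there is the case $j=i$.

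Suppose that the orbits $H_ix_j$ and $H_jx_i$ have finite sizes $d$ and $d'$. Let $(z,w)\in X_{ij}$, with $A_i(z)\in T$, and transport $(z,w)$ to $(x_i,x_j)$. The same transport maps the points of $X_{ij}$ with first coordinate $z$ injectively into $\{x_i\}\times H_ix_j$, by (1). So almost every fibre of the first projection of $X_{ij}$ has at most $d$ points. Likewise, almost every fibre of the second has at most $d'$ points. The area of a complex curve is the sum of the areas of its two projections, counted with multiplicity. Hence $X_{ij}$ has area at most $(d+d')\pi R^2$ in the ball of radius $R$, and is algebraic by Theorem~\ref{th:stoll}. If $d=d'=1$, then it is the graph of a M\"obius map, which proves (3).

Conversely, an irreducible polynomial relation between $\phi_i$ and $\phi_j$ holds on all of $X_{ij}$, and so forces both orbits to be finite.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{S.main}
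The proof has four steps. First we extend the count of vanishing branches in Section~\ref{S.simple} to arbitrary entire functions. Second, we give a criterion for equivalence when the germs $\phi_i$ parametrise an algebraic curve. The idea is to find an additive relation to go with \eqref{eq:main}, since two quantities are determined by their sum and their product. In the third and fourth steps we treat rational and transcendental $A_i$ in turn.

\begin{proposition}\label{prop:count}
We have
\begin{equation}\label{eq:count}
\chi_1(\sigma x_1)+\chi_2(\sigma x_2)=\chi_3(\sigma x_3)+\chi_4(\sigma x_4),\qfor\sigma\in G.
\end{equation}
\end{proposition}
\begin{proof}
Let $V_i$ be the component of $A_i^{-1}(\Delta)$ containing $\sigma x_i$. Fix an index $j$, and a point $z_j\in V_j$ with $t:=A_j(z_j)\in T$; such points are dense in $V_j$. Join $\sigma x_j$ to $z_j$ in $V_j$, avoiding the critical points of $A_j$, and approximate the image of this path by a good path in $\Delta$. Since \eqref{eq:main} persists under continuation, transport along this path completes $z_j$ to a quadruple such that
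\begin{equation}\label{eq:quad}
z_1z_2=z_3z_4,\quad\text{with }z_i\in V_i\text{ and }A_i(z_i)=t\text{ for all }i.
\end{equation}

Suppose that \eqref{eq:count} fails. By symmetry, we can assume that its left side is the larger. If the left side equals two, then \eqref{eq:size} and \eqref{eq:quad} give $4|t|^{2/k}\geq\epsilon|t|^{1/k}/4$. This is false if we take $j=1$ and $z_1$ close to the origin.

So we can assume that $V_1=U_1$, and that $V_i\neq U_i$ for $i\neq1$. Taking $j=2$, we obtain $2|t|^{1/k}|z_2|\geq\epsilon^2/4$. By density, there is $c>0$ such that
\[
|z^kA_2(z)|\geq c,\qfor z\in V_2.
\]
Thus $F:=\epsilon^k/A_2$ is holomorphic in $V_2$, where $1<|F(z)|\leq|z|^k/c$, and $|F|=1$ at the finite boundary points. By the maximum principle $V_2$ is unbounded, and by Theorem~\ref{th:fuchs} the function $F$ has a pole at infinity. Hence $A_2$ is rational with $A_2(\infty)=0$, contrary to Observation~\ref{obs:A}.
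\end{proof}

For the second step, suppose that the field $\C(\phi_1,\dots,\phi_4)$ has transcendence degree one. It is then the field of meromorphic functions on a compact Riemann surface $W$. We write $z_i$ for $\phi_i$ regarded as a function on $W$. Then $z_1z_2=z_3z_4$, and the four functions $A_i(z_i)$ agree away from the poles of $z_1,\dots,z_4$. Corresponding to $\tau=0$ there is a point $P_0\in W$ at which all four functions $z_i$ vanish.

\begin{lemma}\label{lem:sum}
In this situation, let $Z_i:=b_iz_i^\nu$, where $\nu\in\N$ and $b_1b_2=b_3b_4\neq0$. Let $p_1,\dots,p_4$ be complex numbers, not all zero, and set
\[
\Xi:=p_2Z_1+p_1Z_2-p_4Z_3-p_3Z_4.
\]
Call a common pole $P$ of $Z_1,\dots,Z_4$ \emph{centred} if there are constants $e_i$ such that
\[
Z_i-p_i=e_i(Z_1-p_1)+o(1)\quad\text{at }P,\qfor 1\leq i\leq4.
\]
Then the following hold.
\begin{enumerate}[\upshape(1)]
\item At a centred pole, $\Xi$ takes the finite value $2(p_1p_2-p_3p_4)$.
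\item Suppose that $\Xi$ has no poles, and that either $p_1p_2=p_3p_4$ or there is a centred pole. Then $f$ and $g$ are equivalent.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Y:=Z_1-p_1$. At a centred pole, $Z_i=e_iY+p_i+o(1)$, and so
\[
0=Z_1Z_2-Z_3Z_4=(e_1e_2-e_3e_4)Y^2+\kappa Y+o(Y),
\]
where $\kappa:=p_2e_1+p_1e_2-p_4e_3-p_3e_4$. Hence $\kappa=0$. On the other hand,
\[
\Xi=\kappa Y+2(p_1p_2-p_3p_4)+o(1),
\]
and (1) follows.

If $\Xi$ has no poles, then it is constant, and evaluation at $P_0$ shows that $\Xi\equiv0$. By (1), we have $p_1p_2=p_3p_4$ under either hypothesis of (2). So the pairs $\{p_2Z_1,p_1Z_2\}$ and $\{p_4Z_3,p_3Z_4\}$ have the same sum and the same product, and therefore coincide. At least one entry is not the zero function, so $z_j/z_i$ is constant for some $i\in\{1,2\}$ and $j\in\{3,4\}$. Now apply Observation~\ref{obs:mobius}.
\end{proof}

The third step deals with rational $A_i$.

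\begin{proposition}\label{prop:rational}
Suppose that $A_1,\dots,A_4$ are rational. Let $R$ be a M\"obius map with real coefficients and $R(0)\neq\infty$, and set $B_i:=R\circ A_i$. Suppose that all poles of each $B_i$ in $\C$ are simple, and that
\[
B_i(z)\sim a_iz^\ell\quad\text{as }z\to\infty,
\]
where $\ell\geq1$ and $|a_i|>0$ do not depend on $i$. Then $f$ and $g$ are equivalent.
\end{proposition}
\begin{proof}
Each $\phi_i$ is an algebraic function of $\tau$, so the surface $W$ is defined. Let $s$ denote the function $B_i(z_i)$ on $W$, which is independent of $i$. Note that $B_2=B_1^*$ and $B_4=B_3^*$, and so $a_1a_2=a_3a_4$.

Let $P$ be a pole of at least one $z_i$. Then $s(P)=\infty$, so none of the $z_i$ vanishes at $P$, and those that have a pole there all have the same order. Since $z_1z_2=z_3z_4$, there are two possibilities. Either $P$ is a pole of all four functions, or it is a pole of exactly one of $z_1,z_2$ and exactly one of $z_3,z_4$.

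Suppose first that $B_i(z)=a_iz^\ell+O(1)$ at infinity, for all $i$. Take $Z_i:=a_iz_i^\ell$ and $p_i:=1$ in Lemma~\ref{lem:sum}. Each $Z_i$ with a pole at $P$ equals $s+O(1)$ there. So $\Xi$ has no poles, and the result follows.

Otherwise there is an integer $\nu$, with $1\leq\nu<\ell$, such that
\[
B_i(z)=a_iz^\ell\bigl(1+c_iz^{-\nu}+O(z^{-\nu-1})\bigr),
\]
where the $c_i$ are not all zero. Take $Z_i:=z_i^\nu$ and $p_i:=-\nu c_i/\ell$, so that $p_2=\bar p_1$ and $p_4=\bar p_3$. A branch of $(B_i(z)/a_i)^{\nu/\ell}$ equals $z^\nu-p_i+o(1)$ at infinity. Hence, if $P$ is a pole of both $z_i$ and $z_j$, then
\begin{equation}\label{eq:pair}
Z_j-p_j=\omega(Z_i-p_i)+o(1)\quad\text{at }P,
\end{equation}
for a constant $\omega$ of modulus one. In particular, every common pole of all four functions is centred.

\begin{claim}
If $P$ is a pole of exactly two of the $z_i$, then $\Xi$ is finite at $P$, and $p_1p_2=p_3p_4$.
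\end{claim}
\begin{subproof}
By symmetry we can assume that these two are $z_1$ and $z_3$. By \eqref{eq:pair},
\[
\frac{Z_3}{Z_1}=\omega+\frac{p_3-\omega p_1+o(1)}{Z_1}.
\]
The values $z_2(P)$ and $z_4(P)$ are non-zero simple poles of $B_2$ and $B_4$. Hence $Z_2/Z_4$ differs from a constant by $O(1/s)$, which is $o(1/Z_1)$ since $\nu<\ell$. As $Z_3/Z_1=Z_2/Z_4$, we deduce that $p_3=\omega p_1$. It follows that $p_1p_2=p_3p_4$, that $Z_3=\omega Z_1+o(1)$, and that
\[
p_2Z_1-p_4Z_3=\bar p_1(Z_1-\bar\omega Z_3)=o(1).
\]
The other two terms of $\Xi$ are finite at $P$.
\end{subproof}

Thus $\Xi$ has no poles. Since $z_1$ has a pole of one of the two kinds, part (2) of Lemma~\ref{lem:sum} completes the proof.
\end{proof}

In the last step the $A_i$ are transcendental, and so have no expansion of this kind at infinity. We shall obtain the numbers $p_i$ from their symmetries instead. Let $\PP$ be the set of germs, as $\Rea\zeta\to+\infty$, of the form
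\begin{equation}\label{eq:germ}
\gamma(\zeta)=\lambda\zeta+c+u(e^{-\zeta/N}),
\end{equation}
where $\lambda$ is a positive rational, $c\in\C$, $N\in\N$, and $u$ is holomorphic near $0$ with $u(0)=0$. These are convergent Puiseux series at infinity, written in the coordinate $\zeta=\log z$, and they form a group under composition. Set $\tilde A(\zeta):=A_1(e^\zeta)$, and consider the subgroup
\[
\Gamma:=\{\gamma\in\PP:\tilde A\circ\gamma=\tilde A\}.
\]
It contains the translation by $2\pi\ii$.

\begin{lemma}\label{lem:symmetry}
Suppose that $A_1$ is transcendental. Then the following hold.
\begin{enumerate}[\upshape(1)]
\item Every $\gamma\in\Gamma$, written as in \eqref{eq:germ}, has $\lambda=1$ and $\Rea c=0$.
\item Let $\nu>0$. Suppose that $\Gamma$ contains germs $\gamma_m(\zeta)=\zeta+a_me^{-\nu\zeta}+o(e^{-\nu\zeta})$, with $a_m\neq0$, for $m=1,2$. Then $a_1/a_2$ is real.
\end{enumerate}
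\end{lemma}
\begin{proof}
Suppose that $\lambda\neq1$. Passing to the inverse if necessary, we can assume that $\lambda>1$. Take a right half-plane that $\gamma$ maps into itself, and on which $\Rea\gamma'\geq\mu>1$. Then $\gamma$ expands distances there by a factor at least $\mu$. If $\overline{D(\zeta_0,\delta)}$ lies in the half-plane, then its image under the iterate $\gamma^n$ contains $D(\gamma^n(\zeta_0),\mu^n\delta)$, and so contains $\gamma^n(\zeta_0)+2\pi\ii$ for large $n$. Hence $\tilde A$ takes the value $\tilde A(\zeta_0)$ in every punctured neighbourhood of $\zeta_0$, which is impossible. So $\lambda=1$.

We need two remarks about poles. By Observation~\ref{obs:A}, each pole $\zeta$ of $\tilde A$ is simple, with residue $\operatorname{res}(\zeta)\in\N$. If $\gamma\in\Gamma$ and $\Rea\zeta$ is large, then $\gamma(\zeta)$ is also a pole, and
\begin{equation}\label{eq:residue}
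\operatorname{res}(\gamma(\zeta))=\gamma'(\zeta)\operatorname{res}(\zeta).
\end{equation}

\begin{claim}
Let $S\subset\Gamma$ be finite. Suppose that each $\zeta$ of sufficiently large real part satisfies $\Rea\gamma(\zeta)<\Rea\zeta$ for some $\gamma\in S$. Then $\tilde A$ has poles of arbitrarily large real part.
\end{claim}
\begin{subproof}
If not, then $A_1$ has an isolated essential singularity at infinity. So the maximum of $|\tilde A|$ on the line $\Rea\zeta=x$ is strictly increasing for large $x$. Applying the hypothesis at a point where this maximum is attained gives a contradiction.
\end{subproof}

Now suppose that $\gamma\in\Gamma$ has $\Rea c\neq0$; we can assume that $\Rea c>0$. By the claim, with $S=\{\gamma^{-1}\}$, there is a pole $\zeta_0$ so far to the right that the real parts of the poles $\zeta_n:=\gamma^n(\zeta_0)$ grow linearly. Then $\sum|\gamma'(\zeta_n)-1|<\infty$. By \eqref{eq:residue}, the integers $\operatorname{res}(\zeta_n)$ converge, and so $\gamma'(\zeta_n)=1$ for large $n$. This forces $u\equiv0$, so that $A_1(e^cz)\equiv A_1(z)$. Since $A_1(z)\sim z^k$ at the origin, we obtain $|e^c|=1$. This contradiction proves (1).

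Finally, suppose in (2) that $a_1/a_2$ is not real. Then there is $\delta>0$ such that, for every $\zeta$, one of the four numbers $\pm a_me^{-\nu\zeta}$ has real part at most $-\delta|e^{-\nu\zeta}|$. So the claim applies with $S=\{\gamma_1^{\pm1},\gamma_2^{\pm1}\}$. By \eqref{eq:residue}, the quotient $(\gamma_1'(\zeta)-1)/(\gamma_2'(\zeta)-1)$ is real at the resulting poles. But it tends to $a_1/a_2$ as $\Rea\zeta\to+\infty$, which is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:poles}
Suppose that $A_1$ and $A_i$ are transcendental. Let $z$ and $w$ be non-constant meromorphic functions on a compact Riemann surface, such that $A_1(z)=A_i(w)$ away from their poles. Then $z$ and $w$ have the same poles, and at each of them the ratio of the order of $w$ to that of $z$ is $\deg w/\deg z$.
\end{lemma}
\begin{proof}
If $z$ had a pole at a point where $w$ is finite, then $A_1$ would have a limit, finite or infinite, at infinity, and so would be rational. The same applies with $z$ and $w$ exchanged. So the poles are the same.

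At a pole $P$, choose a local coordinate $v$ with $z=v^{-N}$, and put $v=e^{-\zeta/N}$. A branch of $\log w$ then becomes a germ $\gamma_P\in\PP$ such that $A_i(e^{\gamma_P(\zeta)})=\tilde A(\zeta)$, and the coefficient $\lambda$ of $\gamma_P$ is the ratio of the orders. If $P'$ is another pole, then $\gamma_{P'}^{-1}\circ\gamma_P\in\Gamma$. By Lemma~\ref{lem:symmetry}, the ratio does not depend on $P$, and the result follows.
\end{proof}

\begin{proposition}\label{prop:transcendental}
If $A_1$ or $A_3$ is transcendental, then $f$ and $g$ are equivalent.
\end{proposition}
\begin{proof}
Write $i\to j$ if $H_i\cap H_j$ has finite index in $H_i$; this relation is transitive. By \eqref{eq:count}, each $\sigma\in H_1$ satisfies $\sigma x_3\in U_3$ or $\sigma x_4\in U_4$. So $H_1$ is covered by at most $2k$ cosets of $H_1\cap H_3$ and $H_1\cap H_4$. By Theorem~\ref{th:neumann}, we have $1\to3$ or $1\to4$. In the same way, there is an arrow from every index to an index on the other side of \eqref{eq:count}. These arrows contain a cycle. Hence $H_i$ and $H_j$ are commensurable for some $i\in\{1,2\}$ and $j\in\{3,4\}$, and we can assume that $(i,j)=(1,3)$.

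By Lemma~\ref{lem:algebraic}, the germs $\phi_1$ and $\phi_3$ are algebraically dependent. By reflection, so are $\phi_2$ and $\phi_4$, and hence $H_2$ and $H_4$ are commensurable. Also, $A_i$ is rational exactly when $\phi_i$ is an algebraic function of $\tau$. It follows that all four functions $A_i$ are transcendental.

\begin{claim}
If $H_1$ and $H_2$ are not commensurable, then $f$ and $g$ are equivalent.
\end{claim}
\begin{subproof}
Exchanging $(1,3)$ with $(2,4)$ if necessary, we can assume that $H_1\cap H_2$ has infinite index in $H_1$. Set $L:=H_1\cap H_3$. Then both $L\cap H_2$ and $L\cap H_4$ have infinite index in $L$. So, given $\sigma\in G$, Theorem~\ref{th:neumann} provides $\eta\in L$ with $\sigma\eta x_2\notin U_2$ and $\sigma\eta x_4\notin U_4$. Applying \eqref{eq:count} to $\sigma\eta$, we obtain
\begin{equation}\label{eq:same}
\chi_1(\sigma x_1)=\chi_3(\sigma x_3),\qfor\sigma\in G.
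\end{equation}
Any point $(z,w)\in X_{13}$ with $A_1(z)\in T\cap\Delta$ can be transported to $\Omega_1\times\Omega_3$ along a good path in $\Delta$. By \eqref{eq:same} and Lemma~\ref{lem:algebraic}, such a point has $z\in U_1$ if and only if $w\in U_3$. When this happens, $1/4\leq|w/z|\leq4$ by \eqref{eq:size}, unless $z=w=0$.

Now regard $z$ and $w$ as functions on the compact Riemann surface of the algebraic curve $X_{13}$. Since $T$ is dense, we have shown that $w/z$ has no zeros or poles where $z$ and $w$ are finite. By Lemma~\ref{lem:poles}, one of $w/z$ and $z/w$ then has no poles at all. So $\phi_3/\phi_1$ is constant, and Observation~\ref{obs:mobius} applies.
\end{subproof}

We can therefore assume that all four groups are commensurable, so that the surface $W$ is defined. Reflection is an automorphism of the field $\C(\phi_1,\dots,\phi_4)$ that maps $\C(\phi_1)$ onto $\C(\phi_2)$, and $\C(\phi_3)$ onto $\C(\phi_4)$. Hence $\deg z_1=\deg z_2$ and $\deg z_3=\deg z_4$. By Lemma~\ref{lem:poles} and the equation $z_1z_2=z_3z_4$, the four functions have the same poles $P$, with the same orders $N_P$. Set
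\[
N:=\deg z_1,\qquad q_3:=z_3/z_1,\qquad q_4:=z_4/z_1,
\]
and note that $z_2/z_1=q_3q_4$. By Observation~\ref{obs:mobius}, we can assume that $q_3$ and $q_4$ are not constant.

\begin{claim}
We have $\deg q_3+\deg q_4<N$.
\end{claim}
\begin{subproof}
The poles of $q_3$ and $q_4$ are zeros of $z_1$. At a zero of $z_1$, let $n_i\geq0$ be the order of vanishing of $z_i$. Since $n_1+n_2=n_3+n_4$, we have
\[
\max(n_1-n_3,0)+\max(n_1-n_4,0)\leq n_1.
\]
The inequality is strict at $P_0$, where every $n_i$ is positive. Now sum over the zeros of $z_1$.
\end{subproof}

Let $\nu>0$ be the largest rational number such that, at every pole $P$, both $q_3-q_3(P)$ and $q_4-q_4(P)$ vanish to order at least $\nu N_P$. Let $\PP_\nu$ be the subgroup of $\PP$ consisting of the germs
\[
\gamma(\zeta)=\zeta+c+ae^{-\nu\zeta}+o(e^{-\nu\zeta}),\qquad a,c\in\C.
\]
To such a germ we associate the affine map $\rho(\gamma)(Z):=e^{\nu c}(Z+\nu a)$, and we call $e^{\nu c}$ its \emph{multiplier}. This map is characterised by
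\begin{equation}\label{eq:rho}
e^{\nu\gamma(\zeta)}=\rho(\gamma)(e^{\nu\zeta})+o(1),
\end{equation}
and so $\rho$ is a homomorphism. Set $\Gamma_\nu:=\Gamma\cap\PP_\nu$. By Lemma~\ref{lem:symmetry}, all multipliers of $\Gamma_\nu$ have modulus one.

As in the proof of Lemma~\ref{lem:poles}, let $\gamma_{P,i}$ express a branch of $\log z_i$ near $P$ in terms of $\zeta=\log z_1$, with $\gamma_{P,1}$ the identity. By the choice of $\nu$, all these germs lie in $\PP_\nu$, and at least one has $a\neq0$. For any poles $P,P'$, and any choices of the branches,
\begin{equation}\label{eq:difference}
\gamma_{P',i}^{-1}\circ\gamma_{P,i}\in\Gamma_\nu.
\end{equation}

\begin{claim}
The maps in $\rho(\Gamma_\nu)$ have a common fixed point.
\end{claim}
\begin{subproof}
Suppose first that every multiplier of $\Gamma_\nu$ is $\pm1$. The translation by $2\pi\ii$ then shows that $2\nu$ is an integer. Let $i\in\{3,4\}$. Since $q_i(P)=e^c$, where $c$ is the constant term of $\gamma_{P,i}$, it follows from \eqref{eq:difference} that $q_i^{2\nu}$ takes the same value at every pole $P$. It does so with multiplicity at least $\nu N_P$. Hence $2\nu\deg q_i\geq\nu N$ for both values of $i$, which contradicts the previous claim.

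So some $\gamma_0\in\Gamma_\nu$ has a non-real multiplier $\mu$. Suppose that the unique fixed point of $\rho(\gamma_0)$ is not fixed by $\rho(\gamma)$, for some $\gamma\in\Gamma_\nu$. Then these two affine maps do not commute. So the commutator $\gamma_1$ of $\gamma_0$ and $\gamma$ has $c=0$ and $a=a_1\neq0$. The conjugate $\gamma_2:=\gamma_0\circ\gamma_1\circ\gamma_0^{-1}$ has $c=0$ and $a=\mu a_1$. This contradicts part (2) of Lemma~\ref{lem:symmetry}.
\end{subproof}

Let $p_1$ be this fixed point, and set $p_i:=\rho(\gamma_{P,i})(p_1)$. By \eqref{eq:difference}, the number $p_i$ depends neither on $P$ nor on the branch of $\log z_i$. The $p_i$ are not all zero, because some $\gamma_{P,i}$ has $a\neq0$. Adding $2\pi\ii$ to the branch shows that $p_i=e^{2\pi\ii\nu}p_i$ for every $i$, and so $\nu$ is an integer.

Set $Z_i:=z_i^\nu$. By \eqref{eq:rho}, at each pole $P$ we have
\[
Z_i=\rho(\gamma_{P,i})(Z_1)+o(1)=p_i+e_i(Z_1-p_1)+o(1),
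\]
where $e_i$ is the multiplier of $\gamma_{P,i}$. So every pole is centred, and the two parts of Lemma~\ref{lem:sum} show that $f$ and $g$ are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{prop:transcendental}, we can assume that $A_1$ and $A_3$ are rational. Then $f=Pe^Q$ and $g=\tilde Pe^{\tilde Q}$, for polynomials $P,Q,\tilde P,\tilde Q$. Since $f$ is transcendental, $Q$ has a leading term $bz^\ell$ with $\ell\geq1$. Hence $\log M(r,f)\sim|b|r^\ell$ as $r\to\infty$. The same holds for $g$, so $\tilde Q$ has leading term $\tilde bz^\ell$ with $|\tilde b|=|b|$. Thus $A_1(z)\sim\ell bz^\ell$ and $A_3(z)\sim\ell\tilde bz^\ell$ at infinity. By Observation~\ref{obs:A}, Proposition~\ref{prop:rational} applies, with $R$ the identity.
\end{proof}

\section{Functions determined by small radii}\label{S.local}
Large radii were used only in the last paragraph of Section~\ref{S.main}. So all the propositions there are available under the hypothesis \eqref{eq:hyp}. For polynomials we need one more fact.

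\begin{lemma}\label{lem:irreducible}
Suppose that $f$ and $g$ are inequivalent polynomials of degree $n$, both with simple zeros. Then the curve $A_i(z)=A_j(w)$ is irreducible, for $i\in\{1,2\}$ and $j\in\{3,4\}$.
\end{lemma}
\begin{proof}
Both $A_i$ and $A_j$ have degree $n$. Let $X$ be the compact Riemann surface of a component of the curve, and set $t:=A_i(z)=A_j(w)$. Then $z$ and $w$ have the same degree $d$ on $X$, the genus of $X$ is at most $(d-1)^2$, and $\deg t=nd$. The values of $d$ for the different components add up to $n$. The function $q:=w/z$ is not constant. Indeed, $w=cz$ would give $A_j(cz)\equiv A_i(z)$, so that $c^k=1$ and $f_j(cz)\equiv f_i(z)$.

At a pole of $t$, the values $z_0$ of $z$ and $w_0$ of $w$ are simple zeros of $f_i$ and $f_j$. We have $A_i(z)=z_0/(z-z_0)+O(1)$, and similarly for $A_j$. So $1/t$ is a local coordinate on $X$, and
\[
z=z_0\bigl(1+1/t+O(t^{-2})\bigr),\qquad w=w_0\bigl(1+1/t+O(t^{-2})\bigr).
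\]
Hence $t$ has $nd$ distinct poles, and each is a critical point of $q$. By the Riemann--Hurwitz formula,
\[
nd\leq2(d-1)^2-2+2\deg q.
\]
Now $\deg q\leq2d$, with strict inequality if the component passes through $(0,0)$. So every component has $d\geq n/2$, and at least one has $d>n/2$. There is therefore only one component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
In case (a), the function $A_1$ is transcendental by Observation~\ref{obs:A}, and Proposition~\ref{prop:transcendental} applies.

In case (b) we have $k=1$, so $\Omega_i\cap U_i=\{x_i\}$. Then \eqref{eq:count} gives $H_1\cup H_2=H_3\cup H_4$. As in Section~\ref{S.simple}, it follows that $H_i=H_j$ for some $i\in\{1,2\}$ and $j\in\{3,4\}$. We conclude by part (3) of Lemma~\ref{lem:algebraic} and Observation~\ref{obs:mobius}.

In case (c), after normalisation, $f$ is a polynomial of some degree $n$ with simple zeros. So $\deg A_1=A_1(\infty)=n$. By Proposition~\ref{prop:transcendental}, we can assume that $A_3$ is rational. Then $G$ is finite. Let $S(\sigma)$ denote the common value of the two sides of \eqref{eq:count}.

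\begin{claim}
The function $g$ is also a polynomial of degree $n$ with simple zeros.
\end{claim}
\begin{subproof}
Since $G$ is transitive on $\Omega_i$, the mean of $\chi_i(\sigma x_i)$ over $G$ is $k/\deg A_i$. Averaging \eqref{eq:count} gives $\deg A_3=n$. At a pole of $z_1$ on $W$, all four functions $A_i(z_i)$ equal $n$. So $z_2$ does not vanish there, and hence $z_3$ or $z_4$ has a pole. Thus $A_3(\infty)=n$. By Observation~\ref{obs:A}, the function $g$ is a polynomial of degree $n$, and it has $\deg A_3=n$ distinct zeros.
\end{subproof}

Suppose that $f$ and $g$ are not equivalent. By Lemmas~\ref{lem:irreducible} and~\ref{lem:algebraic}, the group $G$ is transitive on $\Omega_i\times\Omega_j$, for $i\in\{1,2\}$ and $j\in\{3,4\}$. For these indices, therefore, $\chi_i(\sigma x_i)\chi_j(\sigma x_j)$ has mean $(k/n)^2$. Multiplying together the two sides of \eqref{eq:count}, we see that $S^2$ has mean $(2k/n)^2$. This is the square of the mean of $S$, so $S$ is constant. Since $S=2$ at the identity, we obtain $k=n$. But then $f=g$ by \eqref{eq:normal}, which is a contradiction.
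\end{proof}

We end by recording what is left of the conjecture. There is no loss of generality in assuming that $f(0)\neq0$.

\begin{corollary}\label{cor:poly}
Let $f$ and $g$ be inequivalent entire functions, with $f(0)\neq0$, such that $M(r,f)=M(r,g)$ for all $r>0$. Then $f$ and $g$ are polynomials of the same degree $n$. Each has a multiple zero, and in each the coefficients of $z$ and $z^{n-1}$ vanish. Moreover, $f'/f$ or $g'/g$ has a multiple zero in $\C\setminus\{0\}$.
\end{corollary}
\begin{proof}
Both functions are polynomials, by Theorem~\ref{th:main}, and they clearly have the same degree. The polynomials $\hat f(z):=z^nf(1/z)$ and $\hat g(z):=z^ng(1/z)$ are also inequivalent, and have the same maximum modulus. All but the last statement now follow from Theorem~\ref{th:local}, applied to both pairs.

For the last statement, take $R(t):=1/(n-t)$. Then
\[
R\bigl(z\hat f'(z)/\hat f(z)\bigr)=zf(1/z)/f'(1/z),
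\]
and similarly for $\hat g$. By the first paragraph of Section~\ref{S.simple}, these two functions have poles of the same order at infinity, with leading coefficients of the same modulus. If the last statement fails, then all their poles in $\C$ are simple. These properties survive the normalisation of $\hat f$ and $\hat g$, so Proposition~\ref{prop:rational} shows that $\hat f$ and $\hat g$ are equivalent. This is a contradiction.
\end{proof}

\begin{thebibliography}{HTW13}
\bibitem[Blu07]{Blu} O. Blumenthal, \emph{Sur le mode de croissance des fonctions enti\`eres}, Bull. Soc. Math. France \textbf{35} (1907), 213--232.

\bibitem[EPS20]{EPS} V. Evdoridou, L. Pardo-Sim\'on and D. J. Sixsmith, \emph{On a result of Hayman concerning the maximum modulus set}, arXiv:2012.07409 (2020).

\bibitem[Fri73]{Fried} M. Fried, \emph{The field of definition of function fields and a problem in the reducibility of polynomials in two variables}, Illinois J. Math. \textbf{17} (1973), 128--146.

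\bibitem[Fuc81]{Fuchs} W. H. J. Fuchs, \emph{A Phragm\'en--Lindel\"of theorem conjectured by D. J. Newman}, Trans. Amer. Math. Soc. \textbf{267} (1981), 285--293.

\bibitem[Gro18]{Gross} W. Gross, \emph{\"Uber die Singularit\"aten analytischer Funktionen}, Monatsh. Math. Phys. \textbf{29} (1918), 3--47.

\bibitem[Har09]{Hardy} G. H. Hardy, \emph{The maximum modulus of an integral function}, Quart. J. Math. \textbf{41} (1909), 1--9.

\bibitem[Hay51]{Hay51} W. K. Hayman, \emph{A characterization of the maximum modulus of functions regular at the origin}, J. Analyse Math. \textbf{1} (1951), 135--154.

\bibitem[HL19]{HL} W. K. Hayman and E. F. Lingham, \emph{Research Problems in Function Theory}, Fiftieth Anniversary Edition, Springer, Cham, 2019; arXiv:1809.07200.

\bibitem[HTW13]{HTW} W. K. Hayman, T. F. Tyler and D. J. White, \emph{The Blumenthal conjecture}, in Complex Analysis and Dynamical Systems V, Contemp. Math. \textbf{591}, Amer. Math. Soc., 2013, 149--157.

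\bibitem[Li26]{Li} Y. Li, \emph{Maximum-modulus points on concentric circles}, arXiv:2610.15067 (2026).

\bibitem[Neu54]{Neumann} B. H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954), 236--248.

\bibitem[Nev70]{Nev} R. Nevanlinna, \emph{Analytic Functions}, Springer, 1970.

\bibitem[PS19]{PS} L. Pardo-Sim\'on and D. J. Sixsmith, \emph{Variations on a theme of Hardy concerning the maximum modulus}, arXiv:1911.05408 (2019).

\bibitem[Rit22]{Ritt} J. F. Ritt, \emph{Prime and composite polynomials}, Trans. Amer. Math. Soc. \textbf{23} (1922), 51--66.

\bibitem[Sto64]{Stoll} W. Stoll, \emph{The growth of the area of a transcendental analytic set. I, II}, Math. Ann. \textbf{156} (1964), 47--78 and 144--170.
\end{thebibliography}
\end{document}
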